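\documentclass[11pt]{article}
\usepackage[margin=3.1cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theoremi}{Theorem}
\renewcommand{\thetheoremi}{\Alph{theoremi}}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Po}{\mathbb{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cO}{\mathcal{O}}
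\newcommand{\Pb}{\overline{P}}
\newcommand{\gon}{\operatorname{gon}}
\newcommand{\Hom}{\operatorname{Hom}}

\title{Gonality and supersingular points of\\ non-arithmetic Teichm\"uller curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an analogue of the Zograf--Abramovich gonality bound for non-arithmetic Teichm\"uller curves. In the Weierstrass, Prym and gothic families, and more generally in every arithmetic orbit closure of rank two and dimension four, the gonality is bounded below by a constant times the hyperbolic area for all discriminants outside a set of arbitrarily small density. The proof uses no spectral gap. We show that, modulo an inert prime~$p$, the zeros of one partial Hasse invariant are defined over a finite field that does not depend on the curve. The reductions of these Teichm\"uller curves therefore give asymptotically good families. For example, the Weierstrass curves with level-three structure and discriminant $D\equiv\pm2 \bmod 5$ have at least $\frac23(g-1)$ points over~$\F_{25}$, where $g$ is their genus.
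\end{abstract}

The gonality $\gon(Y)$ of an algebraic curve $Y$ is the least degree of a non-constant map $Y\to\PP^1$ over an algebraically closed field. For a hyperbolic curve $Y=\Po/\Gamma$ with orbifold Euler characteristic $\chi(Y)$, Brill--Noether theory gives $\gon(Y)\le\frac14|\chi(Y)|+2$. Zograf~\cite{Zo} and Abramovich~\cite{Ab} showed that this is the true order of magnitude for modular curves.

\begin{theorem*}[Zograf, Abramovich]
There is a constant $c>0$ such that $\gon(Y)\ge c\,|\chi(Y)|$ for every quotient $Y$ of $\Po$ by a congruence subgroup of $\mathrm{SL}_2(\Z)$.
\end{theorem*}

The proof combines the Yang--Yau and Li--Yau inequalities with a lower bound, going back to Selberg, for the first eigenvalue of the Laplacian. An older method of Ogg~\cite{Og}, developed by Poonen~\cite{Po}, counts supersingular points modulo a prime. These are the points that make modular curves asymptotically good over $\F_{p^2}$, as Ihara~\cite{Ih} and Tsfasman, Vl\u{a}du\c{t} and Zink~\cite{TVZ} observed. Both methods depend on the arithmeticity of the group.

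It is natural to ask whether the same bound holds for Teichm\"uller curves. Calta~\cite{Ca} and McMullen~\cite{Mc1} found infinitely many non-arithmetic ones in genus two, the Weierstrass curves $W_D$. Further infinite families are the Prym curves~\cite{Mc3}, the gothic curves~\cite{MMW}, and those of~\cite{EMMW}. Euler characteristics were computed in~\cite{Ba,Mo2,MT}, and Mukamel~\cite{Mu} determined the genus of $W_D$. For the arithmetic Teichm\"uller curves in the stratum $\cH(2)$, a linear gonality bound is a consequence of McMullen's expander conjecture (see~\cite{JM}). For the non-arithmetic families we know of no published lower bound of the right order.

Each of these families lies in a $\mathrm{GL}_2^+(\R)$-orbit closure $\cM$ that has rank two and dimension four and is defined by rational equations in period coordinates. We fix such an $\cM$. A non-arithmetic Teichm\"uller curve in $\cM$ parametrizes abelian surfaces with real multiplication by a quadratic order, and we call the discriminant $D$ of this order the discriminant of the curve. An odd prime $p$ is \emph{inert} for the curve if $\bigl(\frac Dp\bigr)=-1$.

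\begin{theoremi}[Theorem~\ref{thm:gon}, Corollary~\ref{cor:density}]
\label{thm:A}
There is an integer $N=N(\cM)$ with the following property. For any two distinct primes $p_1,p_2\nmid N$ there exists $c>0$ such that
\[
\gon(Y)\;\ge\;c\,|\chi(Y)|
\]
for every non-arithmetic Teichm\"uller curve $Y$ in $\cM$ for which $p_1$ and $p_2$ are inert. In particular, for every $\varepsilon>0$, such a bound holds for all discriminants outside a set of density at most $\varepsilon$.
\end{theoremi}

We deduce this from a result over finite fields. It is stated for \emph{level curves}, which are covers of bounded degree of Teichm\"uller curves, obtained by numbering the zeros of the differential and adding a level-three structure. We write $\lambda(C)$ for the second Lyapunov exponent of the family of abelian surfaces over a level curve~$C$.

\begin{theoremi}[Theorem~\ref{thm:points}]
\label{thm:B}
For every prime $p\nmid N$ there is a power $q$ of $p$ with the following property. Let $C$ be a level curve in $\cM$ for which $p$ is inert. Then the smooth compactification of $C$ has potentially good reduction above $p$, and $\lambda(C)\ge1/p$. If $\lambda(C)>1/p$, the reduction has a model over $\F_q$ with at least
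\[
\tfrac12\bigl(p\,\lambda(C)-1\bigr)\,|\chi(C)|
\]
rational points.
\end{theoremi}

The points in Theorem~\ref{thm:B} are the zeros of one of Goren's partial Hasse invariants~\cite{Go}. For curves of genus zero, and for primes outside a finite set depending on the curve, these zeros were described by Bogo and Li, who express the degrees of the partial Hasse invariants through Lyapunov exponents (see~\cite{BL} and the references there). Bouw and M\"oller~\cite{BM} studied the reductions of $W_{13}$ and $W_{17}$, and Kumar and Mukamel~\cite{KM} examined the bad primes of $W_D$ for small fundamental $D$. The new point is uniformity: the prime $p$ and the field $\F_q$ stay fixed while the curve varies. The reason is that all these zeros, on all these curves, lie over a single finite subset of the projectivization of $\cM$ modulo~$p$.

In genus two we make everything explicit at the prime $5$.

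\begin{theoremi}[Section~\ref{sec:five}]
\label{thm:C}
Let $D\equiv\pm2\bmod5$ be a positive discriminant. Every level curve $C$ over $W_D$ reduces to a curve over $\F_{25}$ with at least $|\chi(C)|/3$ rational points. Every component $Y$ of $W_D$ satisfies $\gon(Y)\ge|\chi(Y)|/78$.
\end{theoremi}

Our method needs an inert prime of bounded size. It does not give one constant for all discriminants, and it says nothing about arithmetic Teichm\"uller curves. Theorem~\ref{thm:A} therefore falls short of the following statement, which we expect to be true.

\begin{conjecture*}
There is a constant $c(\cM)>0$ such that $\gon(Y)\ge c(\cM)\,|\chi(Y)|$ for every Teichm\"uller curve $Y$ in $\cM$.
\end{conjecture*}

\section{Abelian surfaces over an orbit closure}
\label{sec:setup}

Let $\cM$ be an orbit closure in a stratum of abelian differentials $(X,\omega)$ of genus $g$ with $n$ zeros. Our hypothesis means that its tangent space is defined over $\Q$, has dimension four, and maps injectively to the absolute cohomology $H^1(X,\C)$. We use the following case of a theorem of Filip.

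\begin{theorem*}[Filip~\cite{Fi}]
The locus $\cM$ is an algebraic variety defined over $\overline\Q$. Over $\cM$, the Jacobian of $X$ contains an abelian surface $A$ whose first cohomology is the image of the tangent space of $\cM$. The difference of any two zeros of $\omega$ projects to a torsion point of $A$.
\end{theorem*}

Number the zeros of $\omega$, add a level-three structure on $X$, and divide by the scaling of $\omega$. Let $P$ be a component of the normalization of the resulting cover of $\PP\cM$. It is a smooth quasi-projective threefold, and it carries a polarized abelian surface $A\to P$. Let $e\colon\mathrm{Jac}(X)\to A$ be an integral multiple of the orthogonal projection. Through $e$ we regard invariant forms on $A$ as forms on $X$. We then have vector bundles
\[
L\;\subset\;\cE\;\subset\;H:=H^1_{\mathrm{dR}}(A/P)
\]
of ranks $1$, $2$ and $4$, where $\cE$ is the Hodge bundle of $A$ and $L$ is spanned by $\omega$. Since periods are local coordinates on $\cM$, the Gauss--Manin connection induces an isomorphism
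\begin{equation}
\label{eq:period}
T_P\;\xrightarrow{\ \sim\ }\;\Hom(L,H/L),\qquad v\longmapsto(\omega\mapsto\nabla_v\omega).
\end{equation}

Let $\gamma$ be a path on $X$ that is closed or joins two zeros of $\omega$. By the torsion statement there is a unique class $[\gamma]\in H_1(A,\Q)$ such that
\begin{equation}
\label{eq:class}
\int_\gamma\omega'=\int_{[\gamma]}\omega'\qquad\text{for all }\omega'\in\cE .
\end{equation}
This class varies continuously and is rational, so it is locally constant on $P$.

Let $Y$ be a non-arithmetic Teichm\"uller curve in $\cM$. A \emph{level curve} over $Y$ is the normalization $C$ of a component of the preimage of $Y$ in $P$. The map $C\to Y$ is a covering of orbifolds. M\"oller~\cite{Mo1} proved that the smallest abelian subvariety of $\mathrm{Jac}(X)$ carrying $\omega$ has real multiplication by the trace field of $Y$, with $\omega$ as an eigenform. As $Y$ is non-arithmetic, this subvariety is $A$ and the field is quadratic. Let $D$ be the discriminant of the largest order of this field that acts on $A$. Over $C$ we obtain an endomorphism $\theta$ of $A$ with
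\begin{equation}
\label{eq:theta}
\theta\text{ self-adjoint},\qquad\theta^2=D,\qquad\theta^*|_L=\sqrt D .
\end{equation}
Write $\cE=L\oplus L'$ for the decomposition into eigenspaces. Both line bundles extend to the smooth compactification $\overline C$ by means of the semi-abelian extension of $A$. By~\cite{Mo1}, the Kodaira--Spencer map identifies $L^{2}$ with the logarithmic cotangent bundle of $\overline C$. Thus
\begin{equation}
\label{eq:deg}
\deg L=\tfrac12|\chi(C)|,\qquad \deg L'=\tfrac12\lambda(C)\,|\chi(C)|,
\end{equation}
where we take the second equality as the definition of $\lambda(C)$.

\section{The boundary of the orbit closure}
\label{sec:boundary}

The normalization of $\overline M_{g,n}$ in the space of curves with level-three structure is projective and carries a stable pointed curve~\cite[\S2.24]{dJ}. Let $\Pb$ be the normalization of the closure of the image of $P$ in the projectivized Hodge bundle over this space. A point of the boundary $\Pb\smallsetminus P$ gives a singular stable pointed curve $X_0$ and a non-zero stable differential $\omega_0$, up to scaling.

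Homomorphisms of semi-abelian schemes over a normal noetherian base extend from dense open subsets~\cite[Proposition I.2.7]{FC}. Hence $e$ extends to an endomorphism of the generalized Jacobian over $\Pb$, and $A$ extends to a semi-abelian subscheme. The line bundle $L$ extends as a subbundle of $\cE$. When a fibre $A_z$ is a torus with character group $\Xi$, we identify $\cE_z$ with $\Xi\otimes k(z)$ by taking logarithmic differentials.

\subsection{Special points}

\begin{definition}
\label{def:special}
A geometric point $z$, in any characteristic, is \emph{special} if one of the following holds:
\begin{enumerate}
\item[(a)] $A_z$ has toric rank one;
\item[(b)] $A_z$ is a torus and $L_z$ is spanned by a character;
\item[(c)] $A_z$ is abelian, $L_z$ restricts to zero on an elliptic curve $E\subset A_z$, and the degree of the polarization on $E$ is invertible in $k(z)$.
\end{enumerate}
\end{definition}

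\begin{lemma}
\label{lem:inert}
Let $z$ be a geometric point of characteristic $p$, with $\bigl(\frac Dp\bigr)=-1$. Suppose that $A_z$ has an endomorphism $\theta$ that preserves $L_z$, satisfies $\theta^2=D$, and is self-adjoint if $A_z$ is abelian. Then $z$ is not special.
\end{lemma}

\begin{proof}
In each case we find a square root of $D$ in $\F_p$. In case (a), $\theta$ acts by an integer on the character group of the toric part. In case (b), it has an eigenvector in $\Xi/p\Xi$.

In case (c), $\operatorname{Lie}E$ is the annihilator of $L_z$, so $\theta$ acts on it by a scalar $\mu$ with $\mu^2=D$. Let $\iota\colon E\to A_z$ be the inclusion and $\iota^\dagger$ its adjoint. Then $\iota^\dagger\iota$ is an integer $d$ prime to $p$. The endomorphism $\iota^\dagger\theta\iota$ of $E$ is self-adjoint, so it is an integer $a$. On $\operatorname{Lie}E$ we get $a=d\mu$, and therefore $\mu\in\F_p$.
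\end{proof}

\subsection{Cusps}

Near a point where $A$ is a torus, $A$ is the quotient of a torus by a period lattice $\Lambda$. The polarization embeds $\Lambda$ in $\Xi$. The periods form a symmetric multiplicative pairing $Q$ on $\Lambda$, whose values are units where $A$ is abelian. The order of $Q$ along a boundary divisor is the monodromy pairing of that divisor~\cite[Chapters II and III]{FC}.

\begin{definition}
\label{def:cusp}
A boundary point $z$ is a \emph{cusp} if $A_z$ is a torus and an \'etale neighbourhood of $z$ is the quotient, by a finite group, of a smooth threefold with the following properties.
\begin{enumerate}
\item The preimage of the boundary is a normal crossing divisor $s_1s_2=0$. The preimage of $z$ lies on the curve $s_1=s_2=0$, over which $A$ is a split torus.
\item There are independent elements $x_1,x_2\in\Lambda$ such that the monodromy pairing along $s_i=0$ has a positive value $a_i$ on $(x_i,x_i)$ and vanishes on the other pairs $(x_j,x_k)$.
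\item Along the curve $s_1=s_2=0$, the line $L$ is spanned by $x_1+rx_2$, where $r$ is a local coordinate on this curve.
\end{enumerate}
\end{definition}

The second half of the next proof is a special case of the description of cylinder deformations by Wright~\cite{Wr} and by Benirschke, Dozier and Grushevsky~\cite{BDG}. We give a direct argument.

\begin{proposition}
\label{prop:boundary}
Let $z$ be a complex boundary point. If $\omega_0$ is non-zero on every component of $X_0$ and $A_z$ is a torus, then $z$ is a cusp. Otherwise $z$ is special.
\end{proposition}

\begin{proof}
Choose a holomorphic disc through $z$ whose other points lie in $P$, and a generator $\omega_t$ of $L$ over it. If $A_z$ is a torus, let $\Gamma\subset H_1(A_t,\Q)$ be the plane spanned by the classes of the vanishing cycles. It is the space of rational cocharacters of $A_z$. The logarithm of the monodromy around $t=0$ then has rank two, and its kernel is $\Gamma$.

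\smallskip
\emph{Suppose first that $\omega_0$ vanishes on some component.} Let $X'$ be a component along which $\omega_t$ vanishes to the highest order $k>0$, and let $\eta$ be the limit of $t^{-k}\omega_t$ on the normalization of $X'$. The zeros of $\eta$ are the marked points of $X'$, and $\eta$ has a pole at every preimage of a node, because $X'$ is on the lowest level of the limiting twisted differential~\cite{BCGGM1}.

There is a path $\gamma$ in the smooth part of $X'$, closed or joining two marked points, with $\int_\gamma\eta\ne0$. Otherwise $\eta=df$ for a rational function $f$ that vanishes at all the marked points. Then $f$ is branched only over $0$ and $\infty$, so $X'$ is a rational curve with one node and at most one marked point. This contradicts stability.

Transport $\gamma$ to the nearby fibres. The class $[\gamma]$ of~\eqref{eq:class} is invariant under monodromy. It is non-zero because $\int_\gamma\omega_t\neq0$ for small $t\ne0$, and $\int_\gamma\omega_t$ tends to $0$. If $A_z$ is a torus, then $[\gamma]\in\Gamma$ is a rational cocharacter that annihilates $\omega_0$, and we are in case (b). If $A_z$ is abelian, some $\omega'\in\cE_z$ has a non-zero period on $[\gamma]$, so $\omega'$ does not vanish on $X'$. The image in $A_z$ of the Jacobian of the normalization of $X'$ is then non-zero, and $\omega_0$ vanishes on it. This is case (c). The remaining possibility is case (a).

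\smallskip
\emph{Suppose now that $\omega_0$ is non-zero on every component.} Its zeros at the marked points account for the whole degree $2g-2$. So it has a simple pole at every node, and by stability every component contains a zero. Let $\gamma_1,\dots,\gamma_k$ be the vanishing cycles. Their $\omega$-periods are non-zero, so $A_z$ has positive toric rank. If this rank is one, then $z$ is special. Assume from now on that $A_z$ is a torus.

Let $\delta_j$ be a path between zeros that crosses $\gamma_j$ once and misses the other vanishing cycles, and put
\[
t_j=\exp\Bigl(2\pi i\int_{\delta_j}\omega\Big/\int_{\gamma_j}\omega\Bigr),
\]
with orientations chosen so that $t_j$ is a smoothing parameter of the $j$-th node. The $t_j$ and the periods of paths avoiding the nodes are local coordinates on the closure of the stratum; see~\cite{BCGGM2}. Paths avoiding the nodes have monodromy-invariant classes, which lie in $\Gamma$. Up to scaling, their periods are therefore determined by the point $r\in\PP(\Gamma^*\otimes\C)$ given by $\omega$. Hence $(r,t_1,\dots,t_k)$ is a finite map on the germ $U$ of $\Pb$ at $z$.

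Each component of the boundary of $U$ gives a vector $\nu\in\Z^k$ of vanishing orders of the $t_j$. Let $\mathfrak a\subset\C^k$ be the span of these vectors. No coordinate vanishes identically on $\mathfrak a$, since each $t_j$ vanishes at $z$. Also $\dim\mathfrak a\ge2$. Otherwise all the $t_j$ would vanish on the same surface, contradicting finiteness.

Let $\mathfrak b\subset\C^k$ be the image of $\Gamma^\perp\subset H^1(A,\C)$ under evaluation on $[\delta_1],\dots,[\delta_k]$, so that $\dim\mathfrak b\le2$. The monodromy around a boundary component fixes $\Gamma$ and sends $[\delta_j]$ to $[\delta_j]+\nu_j[\gamma_j]$. For $\xi\in H^1(A,\C)$ let $\Delta_\xi$ be the diagonal matrix with entries $\xi([\gamma_j])$. Applying the monodromy to $\xi$ shows that $\Delta_\xi\mathfrak a\subset\mathfrak b$. For general $\xi$ the matrix $\Delta_\xi$ is invertible. So both spaces have dimension two and $\Delta_\xi\mathfrak a=\mathfrak b$.

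It follows that $\mathfrak a$ is stable under $\Delta_\xi^{-1}\Delta_{\xi'}$. Group the indices $j$ according to the line spanned by $[\gamma_j]$. For general $\xi$ and $\xi'$, the eigenspaces of this matrix are the coordinate subspaces of the groups. There are at least two groups, because the $[\gamma_j]$ span $\Gamma$. Hence there are exactly two, and each of $\mathfrak a$ and $\mathfrak b$ is the sum of two lines, one supported on each group.

Number the nodes so that $1$ and $2$ lie in different groups. Every $t_j$ has the same zero set as $t_1$ or $t_2$, so $(r,t_1,t_2)$ is finite on $U$. The classes $[\gamma_1],[\gamma_2],[\delta_1],[\delta_2]$ form a basis of $H_1(A,\Q)$, because $\Gamma^\perp$ maps isomorphically to $\mathfrak b$ and $\mathfrak b$ projects isomorphically to the first two coordinates. By~\eqref{eq:period}, the map $(r,t_1,t_2)$ is \'etale away from $t_1t_2=0$.

As $U$ is normal, it is a finite quotient of the polydisc with coordinates $r$ and $s_i=t_i^{1/M}$, for some $M$. Algebraically, this cover is obtained by adjoining $M$-th roots of two smoothing parameters and normalizing. The monodromy pairing along $s_i=0$ is a positive multiple of the square of $[\gamma_i]$. We take for $x_1$ and $x_2$ non-zero elements of $\Lambda$ annihilating $[\gamma_2]$ and $[\gamma_1]$ respectively.
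\end{proof}

\subsection{Admissible primes}

For each prime $p$ we fix an embedding $\overline\Q\subset\overline\Q_p$.

\begin{definition}
\label{def:adm}
An odd prime $p$ is \emph{admissible} if the data $(\Pb,P,A,L)$ and the polarization have a model over the integers of a finite extension of $\Q_p$, with $\Pb$ projective and flat, such that:
\begin{enumerate}
\item $P$ is smooth, $A$ is abelian over $P$, and~\eqref{eq:period} is an isomorphism;
\item every geometric boundary point of the special fibre is special or is a cusp. In the second case the chart of Definition~\ref{def:cusp} exists over the base ring, and $p$ divides neither $a_1a_2$ nor the index of $\Z x_1+\Z x_2$ in $\Xi$.
\end{enumerate}
\end{definition}

\begin{lemma}
\label{lem:adm}
All but finitely many primes are admissible.
\end{lemma}

\begin{proof}
Spread the data out over $\cO_K[1/N]$, for a number field $K$. Condition 1 holds after enlarging $N$. The cusps of Proposition~\ref{prop:boundary} form a constructible set covered by finitely many charts, and these charts also spread out.

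Divide the rest of the boundary into irreducible locally closed subsets on which the toric rank is constant. The geometric generic point of such a subset can be regarded as a complex point, so it is special. The character or the elliptic curve that shows this is defined over a finite cover of a dense open part of the integral model of the subset. We conclude by noetherian induction, inverting the degrees of the finitely many elliptic curves that occur.
\end{proof}

From now on $N$ denotes the product of the primes that are not admissible. It depends only on $\cM$.

\section{Teichm\"uller curves at inert primes}
\label{sec:red}

In this section $p$ is admissible and $C$ is a level curve of discriminant $D$ for which $p$ is inert.

\subsection{Good reduction}

Let $\cW_D$ be the scheme of pairs $(z,\theta)$, where $z$ is a point of the integral model of $P$ and $\theta\in\mathrm{End}(A_z)$ satisfies~\eqref{eq:theta}. It is finite and unramified over $P$, by the rigidity of homomorphisms and the N\'eron property. Since $\sqrt D\in W(\F_{p^2})$, its special fibre is defined over a finite field $\F_{q_0}$ independent of $D$. Over $\cW_D$ we have a decomposition $H=H_+\oplus H_-$ into the eigenspaces of $\theta$ for $\pm\sqrt D$. Each has rank two, and $L\subset H_+$.

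\begin{lemma}
\label{lem:tangent}
At each geometric point, \eqref{eq:period} embeds the tangent space of the fibre of $\cW_D$ in the line $\Hom(L,H_+/L)$.
\end{lemma}

\begin{proof}
The tangent space injects into that of $P$. If $\theta$ deforms along a tangent vector $v$, it commutes with $\nabla_v$. If $\omega$ also remains an eigenform, then $\nabla_v\omega\in H_+$.
\end{proof}

In particular $C$ is a component of the generic fibre of $\cW_D$. Let $\cO$ be a finite extension of $W(\overline\F_p)$ over which $C$ and the model are defined. Let $\cC$ be the normalization of the closure of the image of $C$ in $\Pb_\cO$.

\begin{proposition}
\label{prop:good}
The scheme $\cC$ is smooth and projective over $\cO$, with generic fibre $\overline C$. Its special fibre is connected and has only finitely many points over the boundary, all of them over cusps. The complement of these points is a connected component of $\cW_D\otimes\overline\F_p$.
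\end{proposition}

\begin{proof}
Since $\cC$ is normal, $\theta$ extends over $\cC$ and preserves $L$. By Lemma~\ref{lem:inert}, every closed point of $\cC$ maps to $P$ or to a cusp.

The closure of $C$ in $\cW_D$ is flat of relative dimension one. By Lemma~\ref{lem:tangent} it is smooth, and its special fibre is open and closed in that of $\cW_D$. The part of $\cC$ over $P$ is finite and birational over this closure, so the two coincide.

Now take a closed point of $\cC$ over a cusp, and let $S$ be its completed local ring. Let $R$ be the completed local ring of the smooth chart of Definition~\ref{def:cusp}. The branch of the image of $\cC$ given by $S$ lifts to a two-dimensional quotient domain $R/\mathfrak p$. If $S'$ denotes the normalization of $R/\mathfrak p$, then $S$ is the ring of invariants of a finite group acting on $S'$.

Over $R$ the formal completion of $A$ is a split torus, so $\cE=\Xi\otimes R$, and $L$ is spanned by $x_1+rx_2$ for some $r\in R$. A multiple of $\theta$ by an integer prime to $p$ acts by
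\[
x_1\mapsto\alpha x_1+\kappa x_2,\qquad x_2\mapsto\beta x_1-\alpha x_2,\qquad \alpha,\beta,\kappa\in\Z .
\]
This matrix has no eigenvalue in $\F_p$, so $p\nmid\beta\kappa$. As $L$ is an eigenline, $r$ is equal in $S'$ to a constant $r_0\in\cO$. Property 3 of Definition~\ref{def:cusp} gives $R=\cO[\![r-r_0,s_1,s_2]\!]$.

By property 2, $Q(x_1,x_2)$ is a unit of $R$, and $Q(x_i,x_i)$ is a unit times $s_i^{a_i}$. Self-adjointness gives $Q(\theta x,x')=Q(x,\theta x')$ over $S'$. Applied to $x_1$ and $x_2$, this becomes
\[
s_1^{a_1\beta}=u\,s_2^{a_2\kappa},\qquad u\in R^\times .
\]
The two exponents have the same sign, because $s_1$ and $s_2$ are non-zero non-units of $S'$. They are prime to $p$, so we can extract roots of $u$ and factor the relation. After multiplying $s_1$ by a unit, we find coprime positive integers $m,m'$ such that
\[
(r-r_0,\;s_1^{m}-s_2^{m'})\;\subset\;\mathfrak p .
\]
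The ideal on the left is prime of dimension two, so it equals $\mathfrak p$. Therefore $S'=\cO[\![s]\!]$, with $s_1=s^{m'}$ and $s_2=s^m$. The finite group preserves the boundary, hence the ideal $(s)$. It follows that $S$ is the power series ring over $\cO$ in the norm of $s$. So $\cC$ is smooth at the given point, and the boundary contains no component of the special fibre. Connectedness follows from that of the generic fibre.
\end{proof}

\subsection{Zeros of a partial Hasse invariant}

Let $\cC_0$ be the special fibre of $\cC$. The decomposition $\cE=L\oplus L'$ extends over $\cC$. Verschiebung induces a map $V\colon\cE\to\cE^{(p)}$ on $\cC_0$ that commutes with $\theta$. Since $(\sqrt D)^p=-\sqrt D$ in $\overline\F_p$, it restricts to a map
\[
h\colon L\longrightarrow L'^{\,\otimes p}.
\]
This is one of the two partial Hasse invariants. The simplicity of its zeros is proved by Igusa's argument~\cite{Ig}, and the resulting count agrees with that of~\cite{BL} in genus zero.

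\begin{lemma}
\label{lem:hasse}
The section $h$ has exactly $\frac12(p\lambda(C)-1)|\chi(C)|$ zeros, all simple. In particular $\lambda(C)\ge1/p$. Each zero lies over $P$, and the corresponding abelian surface has $p$-rank zero.
\end{lemma}

\begin{proof}
For a torus $V$ is an isomorphism, so $h$ does not vanish at the cusps. Over $P$, Verschiebung gives a surjection $V\colon H_+\to L'^{\,\otimes p}$ that extends $h$. It is horizontal for the canonical connection on the target. Choose local generators $\omega$ and $\omega'$ of $L$ and $L'$, and a nowhere vanishing local vector field $\partial$. If $V\omega=f\cdot\omega'^{\,\otimes p}$, then $V(\nabla_\partial\omega)=\partial f\cdot\omega'^{\,\otimes p}$. By Lemma~\ref{lem:tangent}, the sections $\omega$ and $\nabla_\partial\omega$ span $H_+$. Hence $f$ and $\partial f$ have no common zero.

So $h$ is non-zero and has simple zeros. Their number is $p\deg L'-\deg L$, which is computed by~\eqref{eq:deg}. At a zero the abelian surface is not ordinary. Its $p$-adic Tate module is a module over $\Z_p[\sqrt D]=W(\F_{p^2})$, so its $p$-rank is even, hence zero.
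\end{proof}

\subsection{A finite set of supersingular points}

Let $\Sigma$ be the set of points $z\in P(\overline\F_p)$ with the following three properties: $A_z$ has $p$-rank zero; $V(L_z)=0$; and $L_z$ is preserved by an endomorphism of $A_z$ that does not act on $\cE_z$ as a scalar. The definition of $\Sigma$ involves neither $C$ nor $D$. By Lemma~\ref{lem:hasse}, every zero of $h$ lies over $\Sigma$.

\begin{proposition}
\label{prop:finite}
The set $\Sigma$ is finite.
\end{proposition}

\begin{proof}
By~\eqref{eq:period}, $L$ is not stable under $\nabla$ along any curve in $P\otimes\overline\F_p$. We show that if $\Sigma$ were infinite there would be such a curve.

Consider first the points of $\Sigma$ at which $V$ does not vanish on $\cE$. They lie in the constructible set where the $p$-rank is zero and $\cE\cap\ker V=L$. If this set is infinite, it contains a smooth curve. Over this curve, Frobenius induces a horizontal map $F\colon H^{(p)}\to H$ with kernel $\cE^{(p)}$ and image $\ker V$. Hence $F^2$ has constant rank one. As the $p$-rank is zero, $F$ is nilpotent, and so $F^3=0$. The image of $F^2$ is therefore contained in $\cE$. It is also contained in $\ker V$, so it equals $L$. Being the image of a horizontal map, $L$ is stable under $\nabla$, a contradiction.

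At the remaining points $V$ vanishes on $\cE_z$, so $A_z$ is superspecial~\cite{Oo}. There are finitely many superspecial surfaces with a polarization of given degree. For each of them the endomorphism ring acts on $\cE_z$ through a finite quotient, which leaves finitely many possible lines $L_z$. So the polarized pairs $(A_z,L_z)$ fall into finitely many isomorphism classes. If one class occurred infinitely often, it would occur along a curve. The pair $(A,L)$ would be constant on an \'etale cover of a dense open part of this curve, and $L$ would again be stable under $\nabla$.
\end{proof}

Choose a finite extension $\F_q$ of $\F_{q_0}$ over which all points $z\in\Sigma$, and all endomorphisms of the surfaces $A_z$, are defined. This field depends only on $\cM$ and $p$.

\begin{theorem}
\label{thm:points}
Let $p$ be admissible, and let $C$ be a level curve for which $p$ is inert. Then $\overline C$ has a smooth projective model over $\cO$, and $\lambda(C)\ge1/p$. If $\lambda(C)>1/p$, the special fibre $\cC_0$ descends to $\F_q$, and
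\[
\#\cC_0(\F_q)\;\ge\;\tfrac12\bigl(p\lambda(C)-1\bigr)|\chi(C)| .
\]
\end{theorem}

\begin{proof}
The first two statements are Proposition~\ref{prop:good} and Lemma~\ref{lem:hasse}. A zero of $h$ is a pair $(z,\theta)$ with $z\in\Sigma$, so it is an $\F_q$-point of $\cW_D$. If $\lambda(C)>1/p$, there is at least one zero. The connected component of $\cW_D\otimes\overline\F_p$ in Proposition~\ref{prop:good} then contains an $\F_q$-point, so it is defined over $\F_q$. The same is true of its smooth compactification $\cC_0$. Lemma~\ref{lem:hasse} gives the number of zeros.
\end{proof}

\section{Gonality}
\label{sec:gon}

Ogg's inequality~\cite{Og} bounds the number of rational points of a curve by means of a map to $\PP^1$ defined over the ground field. We need it for maps defined over the algebraic closure.

\begin{lemma}
\label{lem:ogg}
Let $Z$ be a smooth, projective, geometrically connected curve over $\F_q$. Then $\#Z(\F_q)\le(q+1)\gon(Z)$.
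\end{lemma}

\begin{proof}
Let $f\colon Z\to\PP^1$ be a map of degree $d$ over $\overline\F_q$, and let $f^\sigma$ be its conjugate under the Frobenius automorphism of $\overline\F_q/\F_q$. For $x\in Z(\F_q)$ we have $f^\sigma(x)=f(x)^q$. So $(f,f^\sigma)$ maps $Z(\F_q)$ into the graph of the $q$-th power map in $\PP^1\times\PP^1$. It does not map all of $Z$ into this graph, since $f^\sigma$ has degree $d$ and $f^q$ has degree $qd$. The pullback of the graph is thus an effective divisor of degree $(q+1)d$ containing $Z(\F_q)$.
\end{proof}

\begin{theorem}
\label{thm:gon}
Let $p$ be an admissible prime, and let $q$ be as in Theorem~\ref{thm:points}. Let $Y$ be a non-arithmetic Teichm\"uller curve in $\cM$ for which $p$ is inert, and let $C$ be a level curve over $Y$. Then
\begin{equation}
\label{eq:gon}
\gon(Y)\;\ge\;\frac{p\,\lambda(C)-1}{2(q+1)}\,|\chi(Y)| .
\end{equation}
If a second admissible prime $p'<p$ is inert for $Y$, then
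\[
\gon(Y)\;\ge\;\frac{p-p'}{2p'(q+1)}\,|\chi(Y)| .
\]
\end{theorem}

\begin{proof}
We may assume $\lambda(C)>1/p$. Gonality does not increase under specialization in a smooth family. Theorem~\ref{thm:points} and Lemma~\ref{lem:ogg} therefore give~\eqref{eq:gon} with $C$ in place of $Y$. If $d$ is the degree of $C\to Y$, then $\gon(C)\le d\gon(Y)$ and $\chi(C)=d\,\chi(Y)$, which proves~\eqref{eq:gon}. For the second inequality, apply Theorem~\ref{thm:points} at $p'$ to get $\lambda(C)\ge1/p'$.
\end{proof}

\begin{corollary}
\label{cor:density}
For every $\varepsilon>0$ there exist $c>0$ and a set of discriminants of density at least $1-\varepsilon$ with the following property. Let $Y$ be a non-arithmetic Teichm\"uller curve in $\cM$ whose discriminant lies in this set. Then $\gon(Y)\ge c\,|\chi(Y)|$. Moreover, over any number field of definition, $Y$ has only finitely many points of degree less than $\frac c2|\chi(Y)|$.
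\end{corollary}

\begin{proof}
Choose $k$ admissible primes. Among all discriminants, the conditions of being inert at these primes are independent, and each has density $(p-1)/2p\ge1/3$. The discriminants for which at most one of the primes is inert have density at most $(k+1)(2/3)^{k-1}$. This is less than $\varepsilon$ for large $k$. Let $c$ be the smallest of the constants that Theorem~\ref{thm:gon} attaches to pairs of these primes. The last statement follows from Frey's theorem~\cite{Fr} that a curve with infinitely many points of degree at most $d$ has gonality at most $2d$.
\end{proof}

A sequence of curves over $\F_q$ is \emph{asymptotically good} if the genus tends to infinity and the ratio of the number of rational points to the genus stays bounded away from zero.

\begin{corollary}
Let $p'<p$ be admissible primes. Consider a sequence of level curves $C$ in $\cM$ for which both are inert and $|\chi(C)|\to\infty$. Their reductions form an asymptotically good sequence over $\F_q$, with
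\[
\liminf\frac{\#\cC_0(\F_q)}{\mathrm{genus}(\cC_0)}\;\ge\;\frac p{p'}-1 .
\]
\end{corollary}

\begin{proof}
Use Theorem~\ref{thm:points}, together with $\lambda(C)\ge1/p'$ and $|\chi(C)|\ge2\,\mathrm{genus}(\overline C)-2$. The genus tends to infinity because the number of rational points does.
\end{proof}

\section{Examples}
\label{sec:examples}

\subsection{Prym and gothic curves}

For the Weierstrass curves in genus two, and for the Prym curves in genus three and four, $\lambda(C)$ equals $1/3$, $1/5$ and $1/7$ respectively~\cite{Ba,Mo2}. In these families a single admissible inert prime $p>7$ gives a linear bound in~\eqref{eq:gon}, and the reductions are asymptotically good with ratio at least $p\lambda(C)-1$.

For the gothic curves the Lyapunov exponents depend on the discriminant~\cite{MT}, and we use two inert primes. Theorem~\ref{thm:gon} applies to each irreducible curve separately, so no classification of the components of given discriminant is needed.

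\subsection{The Weierstrass curves modulo $5$}
\label{sec:five}

Let $\cM=\cH(2)$. Then $A$ is the Jacobian, and $P$ is the moduli space of curves $y^2=f(x)$ with level-three structure, where $f$ is a separable monic quintic and $\omega=dx/y$. It is smooth over $\Z[\zeta_3,1/6]$, and we construct $\Pb$ over this ring as in Section~\ref{sec:boundary}.

\begin{proposition}
\label{prop:five}
The prime $5$ is admissible for $\cH(2)$, and one can take $q=25$.
\end{proposition}

\begin{proof}
We first check that~\eqref{eq:period} is an isomorphism in characteristic $5$. The derivative of $\omega$ in the direction of a polynomial $u$ of degree at most four is $-u\,dx/2y^3$. Its class in $H$ vanishes exactly when it has the form
\[
d\Bigl(\frac wy\Bigr)=\frac{(2w'f-wf')\,dx}{2y^3},\qquad\deg w\le2 .
\]
If $w$ has degree $j\in\{1,2\}$, the numerator has degree $j+4$, because $2j-5\ne0$ in $\F_5$. So $w$ is constant, and the map from the five-dimensional space of polynomials $u$ to $H$ has a one-dimensional kernel. It is therefore surjective, and so is~\eqref{eq:period}.

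Next consider a boundary point, and let $X'$ be the component containing the marked Weierstrass point. Suppose that $\omega_0$ vanishes on $X'$. Either $X'$ has geometric genus one, and the point is special of type (a) or (c), or $X'$ contains a non-separating node, and the point is special of type (a) or (b).

If $\omega_0$ does not vanish on $X'$, the curve is irreducible and has an equation $y^2=f(x)$ in which $f$ has one or two double roots. One double root gives type (a). With two double roots, the universal deformation is
\[
y^2=x\bigl((x-1)^2-t_1\bigr)\bigl((x-b)^2-t_2\bigr).
\]
The level structure is defined after adjoining $s_i=t_i^{1/3}$. Along $t_1=t_2=0$ the ratio of the residues of $\omega$ at the two nodes is $\pm\sqrt b$, which is a local coordinate. The point is thus a cusp, with $a_1=a_2=3$ and with $x_1,x_2$ a basis of $\Xi$. This proves admissibility.

It remains to determine $\Sigma$. Write $f=x^5+f_4x^4+\dots+f_0$ and $f^2=\sum c_jx^j$. The Cartier operator sends $x^i\,dx/y$ to $(c_{4-i}^{1/5}+c_{9-i}^{1/5}x)\,dx/y$ for $i=0,1$. So $V\omega=0$ means $c_4=c_9=0$, and the $p$-rank is then zero exactly when $c_8=0$. We have
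\[
c_9=2f_4,\qquad c_8=2f_3+f_4^2,\qquad c_4=f_2^2+2f_1f_3+2f_0f_4 .
\]
These conditions give $f=x^5+f_1x+f_0$. Hence every point of $\Sigma$ is the curve $y^2=x^5+x$, marked at infinity and equipped with some level structure.

This curve is covered by the Hermitian curve $y^6=x^5+x$, so its Frobenius endomorphism over $\F_{25}$ is multiplication by $-5$. All endomorphisms of its Jacobian are therefore defined over $\F_{25}$. Since $-5\equiv1\bmod3$, so are all its level-three structures.
\end{proof}

Theorem~\ref{thm:C} follows from Theorems~\ref{thm:points} and~\ref{thm:gon} with $p=5$, $q=25$ and $\lambda(C)=1/3$. Suppose, for instance, that $D\equiv\pm2\bmod5$ is fundamental and $D\not\equiv1\bmod8$. Then $W_D$ is irreducible~\cite{Mc2}, and $\chi(W_D)=-9\,\zeta_{\Q(\sqrt D)}(-1)$ by~\cite{Ba}. We obtain
\[
\frac3{26}\,\zeta_{\Q(\sqrt D)}(-1)\;\le\;\gon(W_D)\;\le\;\frac94\,\zeta_{\Q(\sqrt D)}(-1)+2 ,
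\]
so the gonality of these curves has exact order $D^{3/2}$.

\end{document}
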